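\documentclass{article}
\usepackage{amssymb, amsthm, amsmath}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
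\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newenvironment{pf}{\noindent {\bf Proof:}}{\hfill $\blacksquare$\medskip}

\title{The Donaldson-Thomas crepant resolution correspondence in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\XX$ be a projective Calabi-Yau orbifold of dimension three and let $Y$ be its crepant resolution. We prove that the generalized Donaldson-Thomas invariants of $\XX$ and of $Y$, which count Gieseker semistable sheaves of every rank, determine each other through finite universal wall-crossing formulas. We do not assume the hard Lefschetz condition. It follows that the Gromov-Witten invariants of $Y$ determine the whole Donaldson-Thomas theory of $\XX$. The main step is to show that the McKay equivalence places the large volume limits of $\XX$ and $Y$ in one connected component of the space of Bridgeland stability conditions.
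\end{abstract}

\tableofcontents

\section{Introduction}

A Calabi-Yau orbifold and its crepant resolution are expected to be two phases of one string theory, so their Donaldson-Thomas (DT) invariants should carry the same information. The crepant resolution conjecture of \cite{bcy} makes this precise under two restrictions: it concerns only sheaves of rank one, and it requires the hard Lefschetz condition. In this article we prove that the two DT theories determine each other, with neither restriction.

\subsection*{Donaldson-Thomas theory}

By an \emph{orbifold CY3} we mean a smooth three-dimensional Deligne-Mumford stack $\XX$ over $\CC$ with trivial generic stabilizer, projective coarse space $X$, $K_\XX\cong\OO_\XX$, and $H^1(\OO_\XX)=0$. Smooth varieties are allowed.

A \emph{polarization} of $\XX$ consists of an ample line bundle $H$ on $X$ and a \emph{generating} vector bundle $V$ on $\XX$, that is, one whose fibres contain every irreducible representation of every stabilizer. The Hilbert polynomial
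$$
P_E(m)=\chi(V,E\otimes H^m)
$$
defines Gieseker stability, and semistable sheaves with fixed Hilbert polynomial form a bounded family \cite{nir}. Unless we say otherwise, $V$ is self-dual and has $\OO_\XX$ as a summand. This can always be arranged by taking $V=\OO_\XX\oplus W\oplus W^\vee$. On a variety we take $V=\OO$.

For a class $v$ in the numerical Grothendieck group, let
$$
J_\XX(v)\in\QQ
$$
be the generalized DT invariant of Joyce and Song \cite{js} which counts the semistable sheaves of class $v$. The rank one invariants are the curve counts. Indeed, if $\operatorname{Pic}\XX$ is torsion-free, then $J_\XX([I_C])$ is the Behrend-weighted Euler characteristic of the Hilbert scheme of class $[\OO_C]$.

\subsection*{The crepant resolution conjecture}

By \cite{bkr,ct}, the component $Y$ of the Hilbert scheme of $\XX$ which contains the non-stacky points is a crepant resolution of $X$, and the universal substack defines an equivalence
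$$
\Psi:D^b(Y)\to D^b(\XX).
$$
We use $\Psi$ to identify the two categories, and we write $N$ for their numerical Grothendieck group. The hard Lefschetz condition says that $Y\to X$ contracts no surface to a point. It fails at every isolated stacky point.

Under this condition, Bryan and Steinberg \cite{bs} expressed the curve counts of $Y$ through their $\pi$-stable pairs. Building on this and on \cite{cal}, Beentjes, Calabrese and Rennemo \cite{bcr} proved the conjecture of \cite{bcy} as an identity of rational functions. Without the condition, even zero-dimensional sheaves on $\XX$ correspond to complexes supported on surfaces in $Y$, and they have non-zero Euler pairings with each other. Toda \cite{to1} studied the resulting wall-crossing for stable pairs and the singularity $\frac13(1,1,1)$. It is then natural to compare the invariants of all classes at once.

\subsection*{Main result}

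\begin{theorem}\label{main}
Let $\XX$ be any polarized orbifold CY3, let $Y$ be its crepant resolution, and let $L$ be any ample line bundle on $Y$. For every $v\in N$, the invariant $J_\XX(v)$ is a universal polynomial in finitely many of the invariants $J_Y(w)$. Conversely, $J_Y(v)$ is a universal polynomial in finitely many of the $J_\XX(w)$.
\end{theorem}

Here \emph{universal} has the following meaning. The polynomials are finite composites of the Joyce-Song formula along explicit paths of central charges. These charges are written in terms of the \emph{numerical data}: the numerical intersection ring of $Y$, the lattice $N$ with the involution given by dualizing on $\XX$, the classes $c_2(Y)$, $H$, $L$, and the class of $V$. The only other inputs are constants which have to be sufficiently large or sufficiently small, so one polynomial serves for any finite collection of orbifolds with the same numerical data. In particular, two such orbifolds have the same invariants if and only if their resolutions do. We do not obtain a closed form for the polynomials, so the theorem does not replace the explicit identity of \cite{bcr}.

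The geometric statement behind theorem~\ref{main} concerns Bridgeland stability. In section~\ref{sec:lift} we construct large volume stability conditions on $\XX$. They lie in a connected component $\Stab^\dagger(\XX)$ of the stability manifold.

\begin{theorem}\label{stab}
The component $\Stab^\dagger(\XX)$ is independent of all choices, and $\Psi$ identifies it with $\Stab^\dagger(Y)$. The derived equivalence of a flop $Y\dashrightarrow Y^+$ identifies $\Stab^\dagger(Y)$ with $\Stab^\dagger(Y^+)$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every generalized DT invariant of an orbifold CY3 is determined by the curve counting DT invariants of its crepant resolution, and hence by the Gromov-Witten invariants of the resolution.
\item The generalized DT invariants of two birational orbifold CY3s determine each other by finitely many applications of the wall-crossing formula.
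\end{enumerate}
\end{corollary}

\begin{remark}
Paths from an orbifold point to a large volume limit were found for local $\PP^2$ in \cite{bm}, and for surfaces in \cite{lr}. Stability conditions on all projective varieties were constructed recently by Chunyi Li \cite{li2}; the case of stacks is raised as a problem in \cite{lll}. For a variety, $\Stab^\dagger(Y)$ is the distinguished component of \cite{lll,che} (remark~\ref{same}), and its independence of the polarization is due to Cheng \cite{che}.

Several of our methods have close precedents. Section~\ref{sec:lift} is a variation on the induction of t-structures by Polishchuk \cite{pol}, and on the construction of Zhirui Li \cite{zli} for Azumaya algebras. Moving $\re Z$ while $\im Z$ is fixed, and viewing hearts as real-rooted polynomials, are ideas from \cite{li1}. For varieties, Gieseker stability is recovered from large volume limits in \cite{xu}. Induction on the discriminant comes from \cite{bms,ft}.
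\end{remark}

The article is organized as follows. Section 2 contains some lemmas for comparing stability conditions, and recalls the wall-crossing formula. In section 3 we give a criterion for two stability conditions with stable points to be joined by a path. Section 4 collects estimates on $\PP^3$. In section 5 we lift stability conditions from $\PP^3$ to an orbifold, and in section 6 we prove theorem~\ref{stab}. In section 7 we locate Gieseker stability in $\Stab^\dagger(\XX)$. In section 8 we show that wall-crossing towards Gieseker stability terminates, and we prove theorem~\ref{main}.

\section{Stability conditions and wall-crossing}

In this section and the next, $Y$ is a smooth projective threefold and $D=D^b(Y)$. A stability condition $\sigma=(Z,\PPP)$ \cite{br1} is always numerical and has the support property on all of $N$: there is a constant $C$ with $\|E\|\le C|Z(E)|$ for every semistable $E$. Its \emph{heart} is $\PPP(0,1]$. We write $\phi^\pm(E)$ for the extreme Harder-Narasimhan (HN) phases of $E$, and $\dist(\sigma,\sigma')$ for the supremum of $|\phi^\pm_\sigma(E)-\phi^\pm_{\sigma'}(E)|$. The \emph{mass} of $E$ is the sum of $|Z|$ over its HN factors.

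We use three standard facts throughout.
\begin{itemize}
\item If $I$ is an interval of length less than one, then the mass, $|Z(E)|$ and $\|E\|$ are comparable on $\PPP(I)$.
\item Stability conditions with the same charge and $\dist<1$ are equal \cite[lemma 6.4]{br1}.
\item Let $Q$ be a quadratic form which is non-negative on $\sigma$-semistable classes. A path of charges starting at $Z$ lifts to a path starting at $\sigma$, provided that $Q$ is negative definite on the kernel of each charge \cite[proposition A.5]{bms}.
\end{itemize}

\subsection*{Comparing stability conditions}

The first lemma is a variant of \cite[lemma 8.11]{bms} and of a lemma in \cite[section 2.2]{lmp}.

\begin{lemma}\label{compare}
Suppose that $\im Z_1=\im Z_2$. Let $\KK$ be a class of objects which is closed under shifts and under the truncations of both t-structures $(\PPP_i(>0),\PPP_i(\le0))$. Assume, for $\{i,j\}=\{1,2\}$, that
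\begin{enumerate}
\item $\Hom(A,B)=0$ for $A\in\KK\cap\PPP_i(>1)$ and $B\in\KK\cap\PPP_j(\le0)$, and
\item $\KK\cap\PPP_i(1)\cap\PPP_j(0)=0$.
\end{enumerate}
Then the two t-structures agree on $\KK$.
\end{lemma}

\begin{pf}
Within $\KK$, the first assumption gives $\PPP_i(>1)\subset\PPP_j(>0)$ and $\PPP_j(\le0)\subset\PPP_i(\le1)$. Let $E\in\KK\cap\PPP_1(>0)$, and let $A\to E\to B$ be its truncation for $\sigma_2$. Both $E$ and $A[1]$ lie in $\PPP_1(>0)$, so $B$ does too. Hence $B\in\PPP_1(0,1]\cap\PPP_2(-1,0]$. This forces $\im Z(B)=0$, so $B\in\PPP_1(1)\cap\PPP_2(0)=0$. By symmetry the two aisles agree on $\KK$, and so do their orthogonals.
\end{pf}

In particular, the heart is constant along any path on which $\im Z$ is constant.

\begin{lemma}\label{convex}
Let $R:N\to\RR$ be linear. Suppose there are $c,\delta>0$ such that $R(E)\ge c|Z(E)|$ for every $\sigma$-semistable $E$ with phase in $(-\delta,\delta)$. Then the segment from $Z$ to $R+i\im Z$ lifts to a path starting at $\sigma$.
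\end{lemma}

\begin{pf}
We may assume $\delta\le\frac14$. Let
$$
Q=R\cdot\re Z+M(\im Z)^2-c'\|\cdot\|^2 .
$$
A semistable object whose phase is within $\delta$ of an integer has $R\cdot\re Z\ge\frac c2|Z|^2$. Any other has $|\im Z|\ge\sin(\pi\delta)|Z|$. So $Q\ge0$ on semistable classes if $M$ is large and $c'>0$ is small. On the kernel of a charge in the segment, $\im Z=0$ and $R\cdot\re Z\le0$, so $Q$ is negative definite there.
\end{pf}

We also use the lemma after rotating by a right angle. In that form it replaces $\im Z$ by a functional which is positive near phase $\half$, and it preserves $\re Z$ and $\PPP(-\half,\half]$.

\begin{lemma}\label{near}
If $\dist(\sigma_1,\sigma_2)<\frac14$, then $\sigma_1$ and $\sigma_2$ are joined by a path.
\end{lemma}

\begin{pf}
By lemma~\ref{convex} we can move $\sigma_1$ to some $\sigma_3$ with charge $\re Z_2+i\im Z_1$, preserving $\PPP_1(0,1]$. By its rotated form we can move $\sigma_2$ to some $\sigma_4$ with the same charge, preserving $\PPP_2(-\half,\half]$. Then $\PPP_4(>1)\subset\PPP_2(>\half)\subset\PPP_3(>0)$ and $\PPP_3(>1)\subset\PPP_2(>\half)\subset\PPP_4(>0)$. Lemma~\ref{compare} gives $\sigma_3=\sigma_4$.
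\end{pf}

\subsection*{The wall-crossing formula}

A stability condition has a \emph{mass-Hom bound} if, for each $A\in D$, the dimension of $\Hom(A,E)$ is at most a constant times the mass of $E$. This property is constant on connected components. It implies that the semistable objects of a fixed class and phase form an open substack, of finite type, of the stack of complexes \cite[theorem 2.35]{hlr}, \cite[section 1.2]{lll}.

Suppose that $Y$ is Calabi-Yau and that $\sigma$ has a mass-Hom bound. Taking the logarithm of $1_{\PPP(\phi)}$ in the motivic Hall algebra and integrating against the Behrend function defines invariants $J^\sigma(v)=J^\sigma(-v)\in\QQ$; see \cite{js,pt}. The number $J^\sigma(v)$ depends only on the semistable objects of class $v$ and their subobjects of equal phase. We call $v$ \emph{semistable} if such objects exist. If
$$
v=v_1+\dots+v_k,\qquad k\ge2,
$$
with each $v_i$ semistable and $Z(v_i)\in\RR_{>0}Z(v)$, we call the $v_i$ \emph{factors} of $v$ at $\sigma$. There are finitely many such decompositions.

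\begin{theorem}[\cite{js,to2}]\label{wcf}
For each $v$ and $\sigma_0$, and for all $\sigma$ close enough to $\sigma_0$,
$$
J^\sigma(v)=J^{\sigma_0}(v)+\sum c(v_1,\dots,v_k)\,J^{\sigma_0}(v_1)\cdots J^{\sigma_0}(v_k),
$$
where the sum is over the decompositions of $v$ into factors at $\sigma_0$. The coefficient is an explicit rational number. It depends only on the pairings $\chi(v_i,v_j)$ and on the ordering of the $\sigma$-phases of partial sums of the $v_i$, and it vanishes if all the $v_i$ have the same $\sigma$-phase.
\end{theorem}

This is \cite[theorem 5.18]{js}, applied in the finite length category $\PPP_0(\phi)$. The Behrend function identities for complexes, which make integration a Poisson morphism, are proved in \cite[section 2]{to2}.

Thus along a compact path, $J^\sigma(v)$ changes by a polynomial in the invariants of the factors of $v$ at finitely many points of the path. To move those factors as well, we need a decreasing quantity.

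\begin{lemma}\label{descent}
Let $\sigma_t$ be a path parametrized by $I=[0,1]$ or $I=[0,1)$. Let $S\subset N$ contain all factors of its members along the path. Suppose that functions $n_t:S\to\RR$ satisfy the following conditions:
\begin{enumerate}
\item $n_t$ is additive on decompositions into factors at $\sigma_t$;
\item $n_t(v)\ge c>0$ whenever $v$ is $\sigma_t$-semistable;
\item $n_t(v)$ is non-increasing on any interval where $v$ is semistable.
\end{enumerate}
Choose any times $t(w)\in I$ for $w\in S$. Then each $J^{\sigma_s}(v)$ with $v\in S$ is a polynomial in invariants $J^{\sigma_t}(w)$ with $w\in S$ and $t\ge t(w)$.
\end{lemma}

\begin{pf}
We may assume that $v$ is $\sigma_s$-semistable, and we use induction on $\lfloor n_s(v)/c\rfloor$. Follow the path from $s$ until $t\ge t(v)$, or until just after $v$ first ceases to be semistable. In the second case the invariant has become zero. Every factor $w$ met at a time $t$ along the way has $n_t(w)\le n_s(v)-c$.
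\end{pf}

\begin{corollary}\label{anytwo}
If $\sigma_0$ and $\sigma_1$ lie in one component, then each $J^{\sigma_0}(v)$ is a polynomial in the $J^{\sigma_1}(w)$.
\end{corollary}

\begin{pf}
Join them by a path with piecewise linear charge. By the support property, lemma~\ref{descent} applies to $n_t(v)=e^{-Ct}|Z_t(v)|$ for large $C$.
\end{pf}

\section{Stability conditions with stable points}

In this section we show that, when points are stable, the imaginary part of the charge often determines the connected component. Let $H$ be a big and globally generated line bundle on $Y$.

\begin{definition}
A stability condition is \emph{$H$-geometric} if
\begin{enumerate}
\item[(G1)] $\OO_p$ is stable of phase $1$ for every $p\in Y$, and
\item[(G2)] $\PPP(>-\delta)\otimes H^{-1}[1]\subset\PPP(>\delta)$ for some $\delta>0$.
\end{enumerate}
\end{definition}

Condition (G2) holds if $\dist(\sigma,\sigma\otimes H)<1$. For a section $s$ of $H$, let $\KK_s$ be the class of objects $E$ for which $s:E\to E\otimes H$ is zero.

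\begin{lemma}\label{killed}
Assume (G2). Let $A\to E\to B$ be a triangle with $A\in\PPP(\ge0)$ and $B\in\PPP(\le0)$. If $E\in\KK_s$, then $A,B\in\KK_s$.
\end{lemma}

\begin{pf}
The map $s$ on $A$ factors through $B\otimes H[-1]$, and the map $s$ on $B$ factors through $A[1]$. By (G2), $\Hom(A\otimes H^{-1}[1],B)=0$.
\end{pf}

\begin{prop}\label{geometric}
Let $\sigma_1$ and $\sigma_2$ be $H$-geometric, with $\im Z_1=\im Z_2$. Then they are joined by a path. If $Z_1=Z_2$, then $\sigma_1=\sigma_2$.
\end{prop}

\begin{pf}
Let $\ell$ be a small real functional with $\ell(\OO_p)=0$. Adding $i\ell$ to both charges preserves the hypotheses \cite[proposition 9.4]{br2}. We may therefore assume that $\im Z$ is \emph{generic}, meaning that its kernel in $N$ is $\mathbb Z[\OO_p]$.

\emph{Step 1: the hearts agree.}
For either stability condition, (G1) implies $\PPP(>0)\subset D^{\le0}$. It also implies that each $B\in\PPP(\le0)$ lies in $D^{\ge-1}$ and has $H^{-1}(B)$ torsion-free. To see this, we may assume that $B$ is stable and is not of the form $\OO_p[-1]$. Serre duality then gives $\Hom(B,\OO_p[j])=0$ for all $p$ and all $j\ge2$, so $B$ is a complex of vector bundles in degrees at least $-1$.

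The second condition of lemma~\ref{compare} holds on all of $D$. Indeed, the class of a non-zero object of $\PPP_i(1)\cap\PPP_j(0)$ would be both a positive and a negative multiple of $[\OO_p]$.

Let $s\ne0$. Objects of $\KK_s$ have torsion cohomology, so $\KK_s\cap\PPP_j(\le0)\subset D^{\ge0}$, while $\PPP_i(>1)\subset D^{\le-1}$. By lemmas~\ref{killed} and~\ref{compare}, the two t-structures agree on $\KK_s$.

Now suppose that $u:A\to B$ is non-zero, with $A\in\PPP_i(>1)$ and $B\in\PPP_j(\le0)$. Then $H^{-1}(u)$ is a non-zero map to a torsion-free sheaf. Choose a point $p$ at which this map is non-zero and all cohomology sheaves of $A$ and $B$ are locally free. Choose sections $s\neq 0$ and $s'$ of $H$ with $s(p)=0$ and $s'(p)\ne0$, and let $S$ be the divisor of $s$. The map
$$
s'u:A\otimes\OO_S\to B\otimes H\otimes\OO_S
$$
is non-zero on $H^{-1}$ near $p$. Its source is an extension of $A$ and $A\otimes H^{-1}[1]$, so it lies in $\PPP_i(>1)$. Its target is an extension of $B\otimes H$ and $B[1]$, so it lies in $\PPP_j(\le1)$. Both belong to $\KK_s$, where the t-structures agree. This is a contradiction, so lemma~\ref{compare} applies to $D$.

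\emph{Step 2: the path.}
We claim that for small $\delta>0$,
$$
\PPP_1(0,\delta)\cap\PPP_2(\half,1]=0=\PPP_1(1-\delta,1]\cap\PPP_2(0,\half].
$$
Suppose that the first intersection contains non-zero objects $A_n$ for a sequence $\delta_n\to0$. We may assume that $[A_n]/\|A_n\|$ converges to some $e\in N_\RR$. Then $Z_1(e)$ is real and positive while $\re Z_2(e)\le0$, so $e$ is not a multiple of $[\OO_p]$. Deform both charges by a small generic $i\ell$ with $\ell(\OO_p)=0$ and $\ell(e)<0$. Afterwards $A_n$ lies in $\PPP_2(>0)\cap\PPP_1(\le1)$, which is the common heart by step 1. But $(\im Z+\ell)(A_n)<0$ for large $n$, a contradiction. The second intersection is treated in the same way.

By the claim, a $\sigma_1$-semistable object $E$ with phase in $(-\delta,\delta)$ lies in $\PPP_2(0,\half]$ or in $\PPP_2(-\half,0]$. Hence $\re Z_2(E)+|\im Z(E)|\ge c\|E\|$ for some $c>0$. After shrinking $\delta$, we can apply lemma~\ref{convex} with $R=\re Z_2$. The resulting path ends at a stability condition with the charge and the heart of $\sigma_2$.
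\end{pf}

\section{Estimates on projective space}

In this section we recall the stability conditions on $\PP^3$ and prove the estimates that we will lift. Write $\ch^\beta=e^{-\beta h}\ch$, where $h$ is the hyperplane class. For $\alpha>0$, $\beta\in\RR$ and $0<\kappa\le2$, set
$$
r=\ch_0,\qquad d=\ch_1^\beta,\qquad \Delta=\ch_1^2-2\ch_0\ch_2,\qquad e_j=\alpha^{2-j}\ch_j^\beta,
$$
$$
x=e_1-\kappa e_3,\qquad y=e_2-\half e_0 .
$$
Let $\coh^\beta$ be the tilt of $\coh(\PP^3)$ at slope $\beta$. On it $d\ge0$, and $\nu=y/d$ is the slope function of tilt stability. If $d=0$ then $y\geq0$, with equality only for zero-dimensional sheaves. Let $\sT$ and $\sF$ consist of the objects of $\coh^\beta$ whose HN slopes satisfy $\nu>0$ and $\nu\le0$ respectively, and let $\AAA=\langle\sF[1],\sT\rangle$.

\begin{theorem}[\cite{bmt,mac,bms}]\label{p3}
\begin{enumerate}
\item The pairs $\tau_{\alpha,\beta,\kappa}=(x+iy,\AAA)$ form a continuous family of stability conditions in which points are stable of phase $1$. Their semistable objects satisfy
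\begin{equation}\label{Q}
k(e_1^2-2e_0e_2)+4e_2^2-6e_1e_3\ge0\qquad\text{for }1<k<6/\kappa .
\end{equation}
\item Let $\fP$ be the set of charges $Z$ for which $t\mapsto Z(e^{th})$ is a cubic with all its roots in the upper half-plane. The universal cover $\widetilde\fP$ is an open subset of $\Stab(\PP^3)$ containing this family.
\item A $\nu$-semistable object has $\Delta\ge0$. Fix $\ch_{\le2}$ with $r>0$ or $r=0<\ch_1$. For $\alpha\gg0$ and any $\beta$ with $d>0$, the $\nu$-semistable objects with these invariants are the pure sheaves which are semistable for the reduced Hilbert polynomial with its constant term omitted.
\end{enumerate}
\end{theorem}

The first two parts are \cite[theorems 8.2 and 8.7]{bms}, with $a=\alpha^2/\kappa$ and $b=0$; their hypothesis is proved for $\PP^3$ in \cite{mac}. For the third, see \cite[sections 2 and 3]{bms} and \cite[section 1]{ft}. The set $\widetilde\fP$ contains stability conditions whose heart is generated by an exceptional collection \cite{bmt,mac}. Hence all its points have a mass-Hom bound; see also \cite[section 1.3]{lll}.

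\begin{lemma}\label{p3heart}
Two points of $\widetilde\fP$ with the same $\im Z$ have the same heart, up to an even shift.
\end{lemma}

\begin{pf}
The argument of $Z(e^{th})$ increases strictly along $\RR\PP^1$. So the zeros of $\im Z(e^{th})$ there are simple, and $\im Z$ determines the sign of $\re Z$ at each of them. Thus no charge on the segment between the two vanishes on $\RR\PP^1$, and the segment lies in $\fP$. The heart is constant along its lift. Finally, the deck transformations of $\widetilde\fP$ are the even shifts.
\end{pf}

Put $k=3/\kappa$ in (\ref{Q}) and eliminate $e_0$ and $e_3$. This gives
\begin{equation}\label{Q2}
e_1^2+\tfrac43e_2^2\le2e_1x+4e_2y .
\end{equation}
So there is an absolute constant $C$ such that semistable objects satisfy
\begin{equation}\label{supp}
|e_0|+|e_1|+|e_2|\le C|x+iy| .
\end{equation}
We have $\partial_\beta e_j=-e_{j-1}/\alpha$. Hence Bridgeland's deformation theorem gives, after enlarging $C$,
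\begin{equation}\label{twist}
\dist(\tau_{\alpha,\beta,\kappa},\tau_{\alpha,\beta',\kappa})\le C|\beta-\beta'|/\alpha .
\end{equation}
Note that $\tau_{\alpha,\beta+1,\kappa}=\tau_{\alpha,\beta,\kappa}\otimes\OO(1)$.

\subsection*{Narrow objects}

\begin{definition}
Let $\alpha\ge16K>0$. An object is \emph{$K$-narrow} at $(\alpha,\beta)$ if its $\tau_{\alpha,\beta,\kappa}$-phases lie in $[-K/\alpha,K/\alpha]$ for every $\kappa\in(0,2]$.
\end{definition}

\begin{lemma}\label{narrow}
A $K$-narrow object $B$ is an iterated extension of zero-dimensional sheaves in degree $1$ and of $\nu$-semistable objects of $\coh^\beta$ with $|\nu|\le4K$.
\end{lemma}

\begin{pf}
The heart $\AAA$ does not depend on $\kappa$, so we may assume that $B$ or $B[1]$ lies in $\AAA$. As $\kappa\to0$, the charge of a fixed object tends to $\alpha d+iy$. Note that $\alpha\tan(\pi K/\alpha)\le4K$.

Case 1: $B\in\AAA$. A non-zero subobject in $\sF[1]$ would have phase greater than $\half$ for small $\kappa$, so $B\in\sT$. The first $\nu$-HN factor of $B$ is a subobject in $\AAA$. It is not zero-dimensional, and letting $\kappa\to0$ shows that it has $\nu\le4K$.

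Case 2: $B[1]\in\AAA$. Write $0\to B'[1]\to B[1]\to B''\to0$ with $B'\in\sF$ and $B''\in\sT$. The quotient $B''$ has $d\ge0$, and phase at least $1-K/\alpha$ for all $\kappa$. So it has $d=y=0$, and it is zero-dimensional. Let $M$ be the last $\nu$-HN factor of $B'$. Then $B[1]$ has a quotient which is an extension of $B''$ by $M[1]$. Letting $\kappa\to0$ gives $\nu(M)\ge-4K$.
\end{pf}

We say that a class on $\PP^3$ has \emph{dimension} $3$ if $r>0$, and dimension $2$ if $r=0<\ch_1$. For such a class and large $\alpha$, there is a unique $\beta=\beta(\alpha)$ at which $y=0$ and $d>0$. In these two cases it is
\begin{equation}\label{ray}
\beta(\alpha)=\frac{\ch_1}{r}-\sqrt{\alpha^2+\frac{\Delta}{r^2}}
\qquad\text{and}\qquad
\beta(\alpha)=\frac{\ch_2}{\ch_1}.
\end{equation}

\begin{lemma}\label{bounded}
\begin{enumerate}
\item Let $B$ be $K$-narrow with $y(B)=0$. Then $\Delta(B)+32K^2r(B)^2\ge0$. Moreover $d(B)>0$, unless $B[1]$ is a zero-dimensional sheaf.
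\item Fix $K$ and a class $w$ of dimension $k\in\{2,3\}$. Let $\alpha\gg0$, and let $B\oplus B'$ be a $K$-narrow object of class $w$ at $(\alpha,\beta(\alpha))$. Then $B$ has cohomology only in degrees $0$ and $1$, the sheaf $H^1(B)$ is zero-dimensional, and $H^0(B)$ is zero or pure of dimension $k$. The maximal slope of $H^0(B)$ is bounded and $\ch(B)$ lies in a finite set, independently of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{pf}
Put $C=4K$. Let $B_l$ be the $\nu$-semistable pieces given by lemma~\ref{narrow}; in the second part, take those of both $B$ and $B'$. Let $r_l,d_l,\nu_l,\Delta_l$ be their invariants, and let $r,d,\Delta$ be the invariants of their sum. We have
$$
(d_l-\nu_lr_l)^2=\Delta_l+(\alpha^2+\nu_l^2)r_l^2
$$
and $d_l>0$, so $u_l=d_l-\nu_lr_l-\alpha|r_l|$ is non-negative. Put $R=\sum|r_l|$ and $u=\sum u_l$. The equation $\sum\nu_ld_l=y=0$ gives
$$
\Big|\sum\nu_l|r_l|\Big|\le\frac{C^2R+Cu}{\alpha},
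\qquad\text{so}\qquad
\sum\nu_lr_l\ge-C(R-|r|)-\frac{C^2R+Cu}{\alpha}.
$$
Since $d=\alpha R+u+\sum\nu_lr_l$ and $\alpha\ge4C$, we obtain
\begin{equation}\label{key}
d-\alpha|r|+\frac{C^2|r|}{\alpha}\ \ge\ \half\big(\alpha(R-|r|)+u\big)\ \ge\ 0 .
\end{equation}
The first part follows, because $\Delta=d^2-\alpha^2r^2$ when $y=0$. For the second part we first bound the $B_l$.

Case 1: $k=3$. The left side of (\ref{key}) is $O(1/\alpha)$. So for large $\alpha$ we have $0\le r_l\le r$ and $u=O(1/\alpha)$. If $r_l$ were zero, $u_l=d_l$ would be a positive integer, so $r_l>0$. Then $d_l/r_l-d/r$ is bounded, and so is $\Delta_l\le2\alpha r_lu_l+u_l^2$.

Case 2: $k=2$. The left side of (\ref{key}) is constant. So for large $\alpha$ every $r_l$ is zero. Then $0<d_l\le d$ and $|\ch_2^\beta(B_l)|\le Cd$, with $\beta$ fixed.

In both cases there are boundedly many $B_l$, and $\ch_{\le2}(B_l)$ lies in a finite set. By theorem~\ref{p3}, for large $\alpha$ they are slope semistable sheaves of pure dimension $k$. So $H^0(B)$ is filtered by subsheaves of the $B_l$. This proves everything except the bound on $\ch_3(B)$. Pure sheaves with fixed $\ch_{\le2}$ and bounded maximal slope have $\ch_3$ bounded above \cite[theorem 4.4]{lan}. Hence $\ch_3(B)$ and $\ch_3(B')$ are bounded above, and their sum is fixed.
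\end{pf}

The next lemma deals with curves.

\begin{lemma}\label{curves}
Fix $n$ and let $\alpha\gg0$. Consider objects with $y\le n$ whose charge has phase in $[\frac18,\frac78]$. Such an object is semistable in $\AAA$ if and only if it is a Gieseker semistable sheaf of dimension one.
\end{lemma}

\begin{pf}
Let $B\in\sT$ have $y(B)\le n$, and suppose that its first $\tau$-HN factor $A$ has phase at least $\frac18$. Then $A\in\sT$, so $e_1(A)\ge0$, and $x(A)\le3y(A)$. By (\ref{Q2}), $e_0(A)$ and $e_1(A)$ are bounded in terms of $n$. So $r(A)=\ch_1(A)=0$, and $A$ is a sheaf of dimension at most one. It has no non-zero subobject in $\sF$, so $B/A\in\sT$.

If $B$ is a one-dimensional sheaf, this shows that $A$ is a subsheaf of $B$. On such sheaves the phase increases with the slope, so Gieseker semistability implies $\tau$-semistability.

Conversely, let $B\in\AAA$ be semistable. By (\ref{supp}), $r(B)=\ch_1(B)=0$. Apply the first paragraph repeatedly to the quotient of $B$ in $\sT$. It shows that this quotient is a sheaf of dimension at most one. The subobject of $B$ in $\sF[1]$ then has $d=0$, so it vanishes. Thus $B$ is a sheaf, and its subsheaves are subobjects in $\AAA$.
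\end{pf}

\section{Lifting stability conditions}\label{sec:lift}

From now on $Y$ is a smooth projective Calabi-Yau threefold. In this section we lift the stability conditions of $\PP^3$ to $D=D^b(Y)$. The following notion lets us treat varieties, orbifolds and flops together.

\begin{definition}
A \emph{chart} on $Y$ is a generically finite map $f:Y\to\PP^3$ together with a vector bundle $T$, such that $\Lambda=Rf_*\mathcal{E}nd(T)$ is a vector bundle and
$$
F=Rf_*(T\otimes-)
$$
induces an equivalence of $D$ with the bounded derived category of coherent $\Lambda$-modules. We write $H=f^*\OO(1)$.
\end{definition}

The functor $F:D\to D^b(\PP^3)$ has a left adjoint $G$, and $FG=\Lambda\otimes-$.

Let $\XX$ be an orbifold CY3 with resolution $Y$, and let $V$ be any generating bundle. After replacing the ample bundle on $X$ by a power, four of its sections give a finite map $X\to\PP^3$, and hence a flat map $q:\XX\to\PP^3$. The exact functor $F_V=q_*(V^\vee\otimes-)$ identifies $\coh(\XX)$ with the category of $q_*\mathcal{E}nd(V)$-modules. Under $\Psi$ this is a chart on $Y$. Its bundle $T$ has fibre $H^0(V^\vee\otimes\OO_{\mathcal Z})$ at the point corresponding to a substack $\mathcal Z\subset\XX$. We call this an \emph{orbifold chart}. Taking $\XX=Y$ shows that any finite map and any non-zero vector bundle form a chart.

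Given a stability condition $\tau$ on $\PP^3$ with slicing $\QQQ$, and an interval $I$, put
$$
D(I)=\{E\in D: FE\in\QQQ(I)\}.
$$

\begin{theorem}\label{lift}
For each chart there are $m,\eta_0>0$, with $m\eta_0<\frac1{16}$, such that the following holds. Let $\tau\in\widetilde\fP$ satisfy $\dist(\tau,\tau\otimes\OO(1))<\eta\le\eta_0$. Then there is a unique stability condition $F^\sharp\tau=(Z_\tau\circ F,\PPP)$ on $D$ with
\begin{equation}\label{close}
|\phi^\pm(E)-\phi^\pm_\tau(FE)|\le m\eta\qquad\text{for all }E\ne0 .
\end{equation}
It depends continuously on $\tau$, it has a mass-Hom bound, and
\begin{equation}\label{exact}
D(>0)\subset\PPP(>0),\qquad D(\le0)\subset\PPP(\le0).
\end{equation}
\end{theorem}

\begin{pf}
Resolving $\Lambda$ by sums of line bundles, we find $m_0$ such that $\Lambda\otimes-$ lowers $\phi^-_\tau$ by at most $\delta=m_0\eta$. Take $m=6m_0$. Write $Z=Z_\tau\circ F$.

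\emph{Step 1: approximate truncations.}
We show that for every $\phi$ there is a t-structure $(\UU_\phi,D(\le\phi))$ with
$$
D(>\phi)\subset\UU_\phi\subset D(>\phi-\delta).
$$
Let $E_0=E$. Given $E_k$, let $U_k\to FE_k\to W_k$ be the $\tau$-truncation at $\phi$, and let $E_{k+1}$ be the cone of $GU_k\to E_k$. Let $U_k'$ be the cone of the unit $U_k\to\Lambda\otimes U_k$, so that $\phi^-(U_k')\ge\phi^-(U_k)-\delta$. The octahedral axiom gives a triangle
$$
U_k'\to W_k\to FE_{k+1}.
$$
Take cohomology in the heart $\QQQ(\phi-\delta,\phi-\delta+1]$. Then $U_k'$ lies in degrees $\le0$ and $W_k$ in degrees $\ge0$, and there are surjections
$$
H^0(W_k)\to H^0(FE_{k+1})\to H^0(W_{k+1}).
$$
The objects $H^0(W_k)$ and their subobjects lie in $\QQQ(\phi-\delta,\phi]$, which has finite length. So these surjections are isomorphisms for large $k$. The map $U_k'\to W_k$ is then zero, which gives $W_{k+1}=W_k$ and $U_{k+1}=U_k'[1]$.

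Hence $\phi^-(U_k)\to\infty$. For large $k$ the cohomology sheaves of $U_k$ lie in lower degrees than those of $W_k$. A standard truncation of $E_k$, as a complex of $\Lambda$-modules, then gives a map $E_k\to B$ with $FB=W_k$. The fibre $A$ of $E\to B$ is an extension of $GU_0,\dots,GU_{k-1}$ and of an object whose image under $F$ is $U_k$. So $A\in D(>\phi-\delta)$. Moreover $\Hom(A,D(\le\phi))=0$: for the $GU_j$ this holds by adjunction, and for the last piece it holds by degree once $k$ is large. If $E\in D(>\phi)$, then every $W_k$ vanishes and $A=E$.

\emph{Step 2: the heart.}
Let $\HH=\UU_{-1/2}\cap D(\le\half)$, the heart of a bounded t-structure. Let $\HH^+$ consist of the objects all of whose non-zero quotients have $\im Z>0$. Let $\HH^-$ consist of those all of whose subobjects have $\im Z\le0$. We claim that $(\HH^+,\HH^-)$ is a torsion pair.

For $E\in\HH$, let $E^0\subset E$ be its truncation in $\UU_0$. If $A\subset E$, then $\im Z(A)\le\im Z(A^0)$. Both $A^0$ and $E^0/A^0$ lie in $D(-\delta,\half]$, so $Z(A^0)$ takes finitely many values, and descending chains of such subobjects terminate. Choose $A=A^0$ which maximizes $\im Z$ and is minimal with this property. Then $A\in\HH^+$ and $E/A\in\HH^-$, which proves the claim.

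Truncating at $0$ and at $\delta$ shows that $\HH^+\subset\UU_0$ and $\HH^-\subset D(\le\delta)$. Thus
$$
\HH^+\subset D(-\delta,\half],\qquad\HH^-[1]\subset D(\half-\delta,1+\delta],
$$
and $Z$ is a stability function on the tilt $\mathcal B=\langle\HH^-[1],\HH^+\rangle$. The aisle $\UU$ of $\mathcal B$ satisfies $\UU_\delta\subset\UU\subset\UU_0$, which gives the second inclusion in (\ref{exact}). For the first, let $E\in D(>0)$, and let $A\to E\to B$ be its truncation with $A\in\UU$. Then $B\in\HH^-\cap D(0,\delta]$, and the sign of $\im Z$ forces $B=0$.

\emph{Step 3: HN filtrations and phases.}
Let $E\in\mathcal B$. By \cite[proposition 3.3]{bay}, $E$ has an HN filtration if $Z$ takes finitely many values on the subobjects $A$ with $\re Z(A)\le\max(0,\re Z(E))$. Let $A'\subset E'$ be the parts of $A$ and $E$ in $\HH^-[1]$. Both $A'$ and $E'/A'$ lie in $D(\half-\delta,1+\delta]$, so $FA'$ has bounded mass. The object $A/A'\in D(-\delta,\half]$ then has $\re Z$ and $\im Z$ bounded above, so $F(A/A')$ has bounded mass too. This proves the finiteness.

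Let $E\in\mathcal B$ be semistable of phase $\phi$. For $\psi\in[3\delta,1-2\delta]$, step 1 gives an exact sequence $0\to A\to E\to B\to0$ in $\mathcal B$ with $A\in D(\psi-\delta,1+\delta]$ and $B\in D(-\delta,\psi]$. Semistability forces $A=0$ if $\psi\ge\phi+\delta$, and $B=0$ if $\psi<\phi$. Together with $\mathcal B\subset D(-\delta,1+\delta]$, this gives $E\in D[\phi-6\delta,\phi+6\delta]$. Since $\Hom(D(>\psi),D(\le\psi))=0$ for all $\psi$, the estimate (\ref{close}) follows for every $E$.

For semistable $E$, the dimension of $\Hom(GB,E)=\Hom(B,FE)$ is at most a constant times $|Z(E)|$. The objects $GB$ generate $D$ under cones and summands, so we have a mass-Hom bound. This implies the support property on $N$ \cite[theorem 2.1]{che}. Two stability conditions satisfying (\ref{close}) are at distance less than one, which gives uniqueness. The same argument identifies a small deformation of $F^\sharp\tau$ with the lift of a nearby $\tau'$, which gives continuity.
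\end{pf}

By uniqueness, lifting commutes with rotating and rescaling the charge.

\begin{lemma}\label{sameheart}
Let $\tau_1$ and $\tau_2$ be as in theorem~\ref{lift}, with the same $\im Z$. Then $F^\sharp\tau_1$ and $F^\sharp\tau_2$ have the same heart, up to an even shift.
\end{lemma}

\begin{pf}
By lemma~\ref{p3heart}, we may assume that $\tau_1$ and $\tau_2$ have the same heart. We check the conditions of lemma~\ref{compare}. By (\ref{close}) and (\ref{exact}), $\PPP_j(\le0)\subset D(\le1)\subset\PPP_i(\le1)$. If $E\in\PPP_i(1)\cap\PPP_j(0)$, then $FE\in\QQQ_i(>0)\cap\QQQ_j(<1)=\QQQ_j(0,1)$. Since $\im Z(E)=0$, this gives $E=0$.
\end{pf}

By (\ref{twist}), there is an $\alpha_0$ such that
$$
\sigma_{\alpha,\beta,\kappa}=F^\sharp\tau_{\alpha,\beta,\kappa}
$$
is defined for all $\alpha\ge\alpha_0$ and all $\beta$ and $\kappa$. The error in (\ref{close}) is at most $K_0/\alpha$ for a fixed integer $K_0$, and we take $\alpha_0>16K_0$. The heart of $\sigma_{\alpha,\beta,\kappa}$, and its category $\PPP(0)$, do not depend on $\kappa$. We write $r(E),x(E),y(E),\ch_j(E)$ and so on for the invariants of $FE$, except in the proof of proposition~\ref{match}, where $\ch_j$ is taken on $Y$.

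\begin{definition}
Let $\Sigma(f,T)$ be the connected component which contains the $\sigma_{\alpha,\beta,\kappa}$. For an orbifold chart we denote it by $\Stab^\dagger(\XX)$.
\end{definition}

\subsection*{Orbifold charts}

\begin{lemma}\label{changeV}
Let $V$ and $V'$ be generating bundles on $\XX$, not necessarily self-dual. The two lifts of $\tau_{\alpha,\beta,\kappa}$ are at distance $O(1/\alpha)$, and they lie in the same component. In particular, $\dist(\sigma_{\alpha,\beta,\kappa},\sigma_{\alpha,\beta,\kappa}\otimes A)=O(1/\alpha)$ for every line bundle $A$ on $\XX$.
\end{lemma}

\begin{pf}
The bundle $V'$ has a left resolution by sums of bundles $V\otimes H^j$. Since $\mathrm{Ext}^4$ vanishes, $V'$ is a summand of the part of this resolution in degrees $[-3,0]$. By (\ref{twist}), $\phi^+(F_{V'}E)\le\phi^+(F_VE)+O(1/\alpha)$. Resolving $V'^\vee$ by sums of $V^\vee\otimes H^j$ gives the corresponding lower bound for $\phi^-$. Now exchange $V$ and $V'$, and apply (\ref{close}) and lemma~\ref{near}. For the last claim take $V'=V\otimes A$.
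\end{pf}

\begin{lemma}\label{dual}
Suppose that $V$ is self-dual, and let $\DD E=E^\vee[1]$ on $\XX$. Then
$$
J^{\sigma_{\alpha,\beta,\kappa}}(v)=J^{\sigma_{\alpha,-\beta-4,\kappa}}(\DD v).
$$
This substitution changes the signs of $r$ and $y$, and preserves $d$ and $\Delta$.
\end{lemma}

\begin{pf}
Let $\DD_0B=B^\vee(-4)[1]$ on $\PP^3$. Serre duality gives $F\DD=\DD_0F$. We have $\ch_j^\beta(\DD_0B)=(-1)^{j+1}\ch_j^{-\beta-4}(B)$. Hence the slicing $\phi\mapsto\DD_0\QQQ_{\alpha,\beta,\kappa}(-\phi)$ defines an $\OO(1)$-geometric stability condition with the charge of $\tau_{\alpha,-\beta-4,\kappa}$. The two are equal by proposition~\ref{geometric}. By the uniqueness of lifts, $\DD$ exchanges the semistable objects of the two lifts. It is an isomorphism of moduli stacks which reverses exact sequences, so it preserves the invariants.
\end{pf}

\section{From the orbifold to the resolution}

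In this section we prove theorem~\ref{stab}. Starting from a chart, we change $\im Z$ so that the points of $Y$ become stable. We then find a large volume stability condition on $Y$ with the same $\im Z$.

Fix a chart $(f,T)$, let $n$ be the rank of $T$, and write $\sigma=\sigma_{\alpha,-2,2}$. By (\ref{twist}) and (\ref{close}), there is a constant $K_1$ with $\dist(\sigma,\sigma\otimes H)<K_1/\alpha$. For a class $\theta\in K(Y)_\QQ$ of rank zero, put
$$
I_\theta(E)=y(E)-\frac\alpha2\,x\big(Rf_*(\theta\otimes E)\big).
$$

\begin{prop}\label{match}
Suppose that $\omega=nH+c_1(\theta)$ is ample and that the following hold.
\begin{enumerate}
\item For each large $\alpha$ there is a $\delta>0$ such that $I_\theta(E)\ge\half|Z(E)|$ for every $\sigma$-semistable $E$ with phase in $(\half-\delta,\half+K_1/\alpha]$.
\item For every $p\in Y$, and every non-zero proper $\Lambda$-submodule $M$ of the module corresponding to $\OO_p$, we have $\chi(Y,\theta\otimes M)>0$.
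\end{enumerate}
Then $\Sigma(f,T)=\Sigma(g,\OO)$ for every finite map $g:Y\to\PP^3$ with $g^*\OO(1)$ numerically proportional to $\omega$.
\end{prop}

\begin{pf}
By the rotated form of lemma~\ref{convex}, $\sigma$ is joined to a stability condition $\sigma'=(x+iI_\theta,\PPP')$ with $\PPP'(-\half,\half]=\PPP(-\half,\half]$. We show that $\sigma'$ is $H$-geometric.

By the first assumption, the $\sigma'$-charge of a non-zero object of $\PPP(-\half,-\half+K_1/\alpha]$ has phase less than $-\frac14$. No such object is a quotient of an object of $\PPP'(-\frac14,\half]$. Hence $\PPP'(>-\frac14)\subset\PPP(>-\half+K_1/\alpha)$, and
$$
\PPP'(>-\tfrac14)\otimes H^{-1}[1]\subset\PPP(>\half)=\PPP'(>\half).
$$
This is (G2).

The sheaf $F\OO_p$ is zero-dimensional, so $\OO_p[-1]\in\PPP(-\half,\half]$, and $I_\theta(\OO_p)=0$. Suppose that $\OO_p$ is not $\sigma'$-stable. Then there is an exact sequence $0\to A\to\OO_p[-1]\to B\to0$ with $A\in\PPP'[0,\half]$ and $B\in\PPP'(-\half,0]$ both non-zero. Apply lemma~\ref{killed} to the linear forms which vanish at $f(p)$. It shows that $FA$ and $FB$ are supported at $f(p)$. Their $\tau$-phases lie in $(-1,1)$, so they are sheaves in degree $1$. Thus $M=A[1]$ is a non-zero proper submodule of $\OO_p$. But then $I_\theta(A)=-\chi(\theta\otimes M)<0$, a contradiction. This is (G1).

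Next we compute $I_\theta$ in terms of Chern characters on $Y$. By Grothendieck-Riemann-Roch,
$$
\ch_j^{-2}\big(Rf_*(\xi\otimes E)\big)=\int_YH^{3-j}\ch(\xi)\ch(E)\Big(1+\frac{c_2(Y)}{12}+\frac{H^2}{6}\Big).
$$
Therefore
$$
I_\theta=\omega\cdot\ch_2+\gamma\cdot\ch_1+\big(c-\half\alpha^2H^2\omega\big)\ch_0,
\qquad\gamma=Hc_1(T)+\ch_2(\theta),
$$
where $c$ does not depend on $\alpha$. By the Hodge index theorem, there is a rational divisor class $b$ with $\omega b=\gamma$ numerically. Choose a vector bundle $T'$ with $c_1(T')/\operatorname{rk}T'=b$. The same formula shows that the function $y$ of the chart $(g,T')$ at $(\alpha',-2)$ is a positive multiple of
$$
\omega\cdot\ch_2+\gamma\cdot\ch_1+\big(c'-c''\alpha'^2\big)\ch_0,\qquad c''>0 .
$$
For large $\alpha$ we can choose $\alpha'$ so that this equals $I_\theta$, and $\alpha'\to\infty$ with $\alpha$. Let $\sigma''$ be the lift of $\tau_{\alpha',-2,2}$ for $(g,T')$, rescaled so that its imaginary part is $I_\theta$.

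By lemma~\ref{changeV}, $\sigma''$ satisfies (G2) for $H$ and for $g^*\OO(1)$. It satisfies (G1) by the argument above, since $\OO_p$ is a simple module in this chart. Proposition~\ref{geometric} now joins $\sigma'$ to $\sigma''$. Finally, $\Sigma(g,T')=\Sigma(g,\OO)$ by lemma~\ref{changeV}.
\end{pf}

\begin{corollary}\label{polar}
The component $\Stab^\dagger(Y)=\Sigma(f,\OO)$ does not depend on the finite map $f$.
\end{corollary}

\begin{pf}
Let $A$ be very ample and take $\theta=\epsilon([A]-1)$ with $\epsilon>0$ rational. The second assumption of proposition~\ref{match} is vacuous. Four general sections of $A$ give an exact sequence
$$
0\to A^{-3}\to(A^{-2})^{\oplus4}\to(A^{-1})^{\oplus6}\to\OO^{\oplus4}\to A\to0 .
$$
By lemma~\ref{changeV}, for large $\alpha$ these line bundles move phases by less than $\frac14$. Hence $\phi^-(E\otimes A)\ge\phi^-(E)$; this is the Bayer property of \cite{li2}. We have
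$$
I_\theta(E)=y(E)+\frac{\epsilon\alpha}2x(E)-\frac{\epsilon\alpha}2x(E\otimes A).
$$
Let $E$ be semistable with phase in $(\half-\delta,\half+K_1/\alpha]$. The second term is at least $-2\epsilon K_1|Z(E)|$. Since $E\otimes A\in\PPP(\half-\delta,1)$, the third term is at least $-C\delta|Z(E)|$, with $C$ independent of $\delta$. So the first assumption holds for all $\epsilon$ below a bound which does not depend on $A$. Every rational ample ray contains a class $H+\epsilon A$ with such an $\epsilon$.
\end{pf}

\begin{corollary}\label{tilting}
Let $(f,T)$ be a chart in which $\OO_Y$ is a summand of $T$. Suppose that $T$ or $T^\vee$ is $f$-globally generated with $f$-ample determinant. Then $\Sigma(f,T)=\Stab^\dagger(Y)$.
\end{corollary}

\begin{pf}
Take $\theta=\epsilon([T]-n)$ in the first case and $\theta=\epsilon(n-[T])$ in the second. For small rational $\epsilon>0$, the class $\omega$ is ample. Let $E$ be semistable with phase within $K_1/\alpha$ of $\half$. Then $FE$ and its summand $Rf_*E$ have phases within $O(1/\alpha)$ of $\half$, so both have $|x|\le C|Z(E)|/\alpha$. The first assumption of proposition~\ref{match} therefore holds for a small $\epsilon$ which is independent of $\alpha$.

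The module corresponding to $\OO_p$ is the fibre $T_p$. The summand $\OO_Y$ gives a line in it. For a submodule $M$, the number $\chi(Y,M)$ is $1$ if $M$ contains this line and $0$ otherwise. In the first case the line generates $T_p$, so a proper submodule has $\chi(\theta\otimes M)=\epsilon\dim M$. In the second case every non-zero submodule contains the line, so $\chi(\theta\otimes M)=\epsilon(n-\dim M)$. This gives the second assumption.
\end{pf}

\subsection*{The proof of theorem~\ref{stab}}

Take an orbifold chart. By lemma~\ref{changeV}, we may assume that $\OO_\XX$ is a summand of $V$, so that $\OO_Y$ is a summand of $T$. Since $q_*$ is exact, $T$ is a quotient of $f^*q_*V^\vee$. Since $V$ is generating, a substack $\mathcal Z$ is determined by the quotient $q_*(V^\vee\otimes\OO_{\mathcal Z})$ of $q_*V^\vee$. So the map from $Y$ to the relative Grassmannian is injective, and $\det T$ is $f$-ample. Corollaries~\ref{tilting} and~\ref{polar} give $\Stab^\dagger(\XX)=\Stab^\dagger(Y)$, for every choice of chart.

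Now let $Y\to X\leftarrow Y^+$ be a flop, and choose a finite map $X\to\PP^3$. Van den Bergh \cite[sections 3 and 4]{vdb} constructs a relative tilting bundle on $Y$ which contains $\OO_Y$ as a summand and is relatively globally generated, with relatively ample determinant. Its strict transform is a relative tilting bundle on $Y^+$ whose dual has these properties. The two have the same Cohen-Macaulay endomorphism algebra, and this defines the flop equivalence. Their duals are therefore charts on $Y$ and $Y^+$ with the same functor $F$, and corollary~\ref{tilting} applies to both. \hfill$\blacksquare$

\begin{remark}\label{same}
The large volume stability conditions of \cite{li2,lll} for a very ample $L$ are $L$-geometric. Their imaginary parts are positive multiples of functions $y$ for a chart $(g,\OO)$ with $g^*\OO(1)=L$. By proposition~\ref{geometric} they lie in $\Stab^\dagger(Y)$.
\end{remark}

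\section{Gieseker stability}

In this section and the next, we fix an orbifold chart for a polarized orbifold CY3 $\XX$, and we write $J=J_\XX$. Sheaves and cohomology sheaves are taken on $\XX$. The Hilbert polynomial $P_E$ is that of $FE$. We show that each $J(v)$ equals $J^\sigma(v)$ for some $\sigma\in\Stab^\dagger(\XX)$.

If $E\in\PPP(0)$ for $\sigma_{\alpha,\beta,\kappa}$, then $FE$ is $K_0$-narrow, because $\PPP(0)$ does not depend on $\kappa$. By (\ref{exact}), sheaves of dimension at most one lie in the heart, and zero-dimensional sheaves lie in $\PPP(1)$.

\begin{prop}\label{low}
Let $v$ have $r=\ch_1=0$, and let $\sigma=\sigma_{\alpha,\beta,\kappa}$.
\begin{enumerate}
\item If $\ch_2(v)=0$ and $\ch_3(v)\ge0$, then $J^\sigma(v)=J(v)$.
\item If $\ch_2(v)>0$, then $J^\sigma(v)=J(v)$ for fixed $\beta,\kappa$ and $\alpha\gg0$.
\end{enumerate}
\end{prop}

\begin{pf}
By lemma~\ref{bounded}, the objects of $\PPP(1)$ with $d=0$ are the zero-dimensional sheaves. This proves the first part.

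In the second part, the phase of $v$ tends to $\half$. By (\ref{close}) and lemma~\ref{curves}, a $\sigma$-semistable object with phase in $[\frac14,\frac34]$ and $y\le y(v)$ is a one-dimensional sheaf. It is Gieseker semistable, because its subsheaves are subobjects in the heart.

Conversely, let $E$ be Gieseker semistable of class $v$. The sheaf $FE$ lies in a bounded family, so by lemma~\ref{curves} its $\tau$-phases tend to $\half$ uniformly. The $\sigma$-HN factors of $E$ then have phases in $[\frac14,\frac34]$, so they are sheaves. Hence $E$ is $\sigma$-semistable. Its subobjects of equal phase are its subsheaves of equal slope.
\end{pf}

Now let $Fv$ have dimension $k\in\{2,3\}$, and let $\rho=\ch_{3-k}$ be the multiplicity. Put $\sigma=\sigma_{\alpha,\beta(\alpha),2}$, where $\beta(\alpha)$ is given by (\ref{ray}). Let $\sigma'$ be the deformation of $\sigma$ with charge $Z+i\epsilon\rho$, for $0<\epsilon\ll1$.

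\begin{prop}\label{high}
For $\alpha$ larger than a bound depending only on $P_v$, we have $J^{\sigma'}(v)=J(v)$. Moreover, the factors of $v$ at $\sigma$ have $\ch_{\le2}$ proportional to that of $v$, and their Hilbert polynomials lie in a finite set which is independent of $\alpha$.
\end{prop}

\begin{pf}
For a class $A$, of rank zero if $k=2$, put $\lambda=\rho(A)/\rho(v)$. Then
$$
y(A)=\big(\ch_2(A)-\lambda\ch_2(v)\big)-\beta\big(\ch_1(A)-\lambda\ch_1(v)\big),
$$
and $\beta\to-\infty$ if $k=3$. So on any fixed finite set of Hilbert polynomials, and for large $\alpha$, the sign of $y(A)$ is the eventual sign of $P_A-\lambda P_v$ with its constant term omitted.

Let $E\in\PPP(0)$ have class $v$, and let $A$ be a subobject of $E$ in $\PPP(0)$. By lemma~\ref{bounded}, $P_A$ lies in a finite set. As $y(A)=0$, the difference $P_A-\lambda P_v$ is a constant. This proves the second claim, and it gives
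$$
x(A)=\lambda x(v)-\frac2\alpha(P_A-\lambda P_v).
$$
Hence the $\sigma'$-semistable objects of class $v$ and phase near $0$ are the $E\in\PPP(0)$ such that
\begin{equation}\label{king}
P_A\le\lambda P_v\qquad\text{for every subobject }A\text{ of }E\text{ in }\PPP(0).
\end{equation}

\emph{Suppose first that $E$ is Gieseker semistable.}
Then $FE$ is a pure sheaf in a bounded family. Consider its HN factors for the reduced Hilbert polynomial with the constant term omitted. By theorem~\ref{p3} and (\ref{ray}), each of them is $\nu$-semistable with $\nu=0$ at some $(\alpha,\beta')$, with $|\beta'-\beta|$ bounded. It has phase $0$ there, for every $\kappa$. By (\ref{twist}), $FE$ is $K$-narrow for some $K$ depending only on $P_v$.

Let $A\to E\to B$ be the truncation with $A\in\PPP(>0)$ and $B\in\PPP(\le0)$. It does not depend on $\kappa$, so $FA\oplus FB$ is $(K+2K_0)$-narrow. By lemma~\ref{bounded}, $H^0(A)$ is a subsheaf of $E$, and $y(A)=y(H^0(A))$. Gieseker semistability gives $y(A)\le0$. Since $A\in\PPP(0,\half)$, we get $A=0$. As $y(E)=0$, it follows that $E\in\PPP(0)$.

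If $A$ is a subobject of $E$ in $\PPP(0)$, then again $H^0(A)\subset E$, and
$$
P_A\le P_{H^0(A)}\le\lambda P_v .
$$
So (\ref{king}) holds. In the case of equality, $A$ is a subsheaf with the same reduced Hilbert polynomial as $E$.

\emph{Suppose conversely that $E$ satisfies (\ref{king}).}
The map $E\to H^1(E)[-1]$ is a morphism in $\PPP(0)$. Its image has $d=0$, so it is a zero-dimensional sheaf in degree $1$. If the image were non-zero, the kernel would violate (\ref{king}). So $E$ is a pure sheaf, and by lemma~\ref{bounded} the sheaf $FE$ lies in a bounded family.

Let $E'\subset E$ be a saturated subsheaf with $P_{E'}\ge\lambda P_v$. By Grothendieck's lemma \cite[lemma 1.7.9]{hl}, $FE'$ lies in a bounded family. So for large $\alpha$ we have $y(E')\ge0$ and $FE'\in\coh^\beta$. By (\ref{exact}), $E'\in\PPP(>-1)$ and $E/E'\in\PPP(\le1)$. Hence $E'\in\PPP(-1,0]$, and $y(E')\ge0$ forces $E'\in\PPP(0)$.

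By lemma~\ref{narrow}, an object of $\PPP(1)$ lies in $D^{\le0}$ and has zero-dimensional $H^0$. It therefore has no non-zero map to the pure sheaf $E/E'$. So $E/E'\in\PPP(0)$, and $E'$ is a subobject of $E$ in $\PPP(0)$. Now (\ref{king}) gives $P_{E'}=\lambda P_v$. Thus $E$ is Gieseker semistable, and its subsheaves with the same reduced Hilbert polynomial are subobjects of equal $\sigma'$-phase.
\end{pf}

\section{Termination and the proof of the main theorem}

It is tempting to finish by moving each class to its Gieseker chamber and applying theorem~\ref{wcf}. This is not yet a proof. The factors met on the way have their own Gieseker chambers, which may lie further out, so the process might not stop. In this section we choose the paths so that it does.

We call an invariant \emph{determined} if finitely many applications of theorem~\ref{wcf}, together with the identities proved above, express it as a polynomial in the $J(w)$.

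\subsection*{Classes aligned with points}

\begin{lemma}\label{aligned}
If $y(v)=0$ at $(\alpha,\beta)$, then $J^{\sigma_{\alpha,\beta,\kappa}}(v)$ is determined.
\end{lemma}

\begin{pf}
The invariant does not depend on $\kappa$, and we may assume that $v$ is the class of an object of $\PPP(0)$. By lemma~\ref{bounded}, $d(v)\ge0$, and
$$
\Delta'=\Delta+32K_0^2r^2
$$
is a non-negative integer on $v$. We use induction on $\Delta'(v)$, for all $(\alpha,\beta)$ at once. The case $d(v)=0$ is proposition~\ref{low}. By lemma~\ref{dual} we may assume $r(v)\ge0$, so that $Fv$ has dimension $2$ or $3$.

Increase $\alpha$ along the curve $\beta=\beta(\alpha)$, and consider a decomposition of $v$ into factors $v_i$ at a point of this curve. Suppose that the vectors $(r(v_i),d(v_i))$ are all proportional. Then $y(v_i)=0$ along the whole curve, so the decomposition does not contribute to the wall-crossing.

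Suppose that they are not all proportional. On the plane $y=0$ we have $\Delta'=d^2-(\alpha^2-32K_0^2)r^2$. This form has signature $(1,1)$, and all the $v_i$ lie in the cone $\Delta'\ge0$, $d\ge0$. Hence $\Delta'(v_i)<\Delta'(v)$ for each $i$, and the contribution is determined by induction.

We may therefore take $\alpha$ as large as we like. By the second claim of proposition~\ref{high}, we can take it so large that the first claim applies to $v$ and to all of its factors with $d>0$. For each of these classes $w$, theorem~\ref{wcf} expresses $J^\sigma(w)$ in terms of $J^{\sigma'}(w)=J(w)$ and the invariants $J^\sigma$ of the factors of $w$. Induction on $|Z(w)|$ finishes the proof.
\end{pf}

\subsection*{All classes}

\begin{prop}\label{all}
For every $\sigma\in\Stab^\dagger(\XX)$ and every $v$, the invariant $J^\sigma(v)$ is determined.
\end{prop}

\begin{pf}
Fix an irrational $\beta$. By corollary~\ref{anytwo} and lemma~\ref{aligned}, it suffices to treat $\sigma_{\alpha,\beta,\kappa}$ and classes with $y(v)>0$. If such a class has $r=\ch_1=0$, we call it a curve class; its degree $y(v)=\ch_2(v)$ is an integer. For $n\ge1$, consider the following statements, each for all $\alpha\geq\alpha_0$ and all $\kappa$.
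\begin{enumerate}
\item[$(A_n)$] The invariants of classes with $0<y<n$ are determined.
\item[$(B_n)$] The invariants of curve classes of degree $n$ are determined.
\end{enumerate}

First, $(A_n)$ implies $(B_n)$. Indeed, we can increase $\alpha$ until proposition~\ref{low} applies, and the factors met on the way have $0<y<n$.

It remains to deduce $(A_n)$ from $(B_1),\dots,(B_{n-1})$. Fix $\alpha$ and let $\kappa$ decrease to $0$. The function $y$ does not change. We apply lemma~\ref{descent} to $S=\{0<y<n\}$ and the function
$$
e^{C\kappa}\max(|x|,y),
$$
where $C$ is large. This function is additive on decompositions into factors. It is bounded below on semistable classes by (\ref{supp}) and (\ref{close}), since $(e_0,e_1,e_2)$ is a non-zero vector in a fixed lattice.

For monotonicity, only the range $|x|\ge y$ needs an argument. After a shift, we may suppose that $E$ is semistable with phase in $[-\frac14,\frac14]$. As $\partial x/\partial\kappa=-e_3$, we must show that $e_3(E)\le Cx(E)$. It is enough to show this for each HN factor $B$ of $FE$, and these have $x(B)\ge\half|Z(B)|$. If $e_3(B)>0$, then $e_1(B)>x(B)$. Inequality (\ref{Q}) with $k=2$, together with (\ref{supp}), bounds $e_1(B)e_3(B)$ by a constant times $|Z(B)|^2$. This gives the required estimate.

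So it suffices to show that each $w\in S$ has a determined invariant for all sufficiently small $\kappa$. For curve classes this is our hypothesis. For any other class $d(w)\ne0$, because $\beta$ is irrational. Put $\nu=y(w)/d(w)$, and consider the functional
$$
h_\kappa=y-\frac{y(w)}{x(w)}\,x .
$$
It vanishes on $w$, and it is the imaginary part of the charge of a rotation and rescaling of $\tau_{\alpha,\beta,\kappa}$. As $\kappa\to0$ it tends to
$$
y-\nu d=\ch_2^{\beta'}-\half\alpha'^2\ch_0,\qquad\beta'=\beta+\nu,\quad\alpha'=\sqrt{\alpha^2+\nu^2}.
$$
This is the function $y$ at $(\alpha',\beta')$. So for small $\kappa$ there is a small deformation $\tau'_\kappa$ of $\tau_{\alpha',\beta',2}$ with the same real part and with imaginary part $h_\kappa$. By lemma~\ref{sameheart},
$$
J^{\sigma_{\alpha,\beta,\kappa}}(w)=J^{F^\sharp\tau'_\kappa}(w).
$$
Now $F^\sharp\tau'_\kappa$ converges to $\sigma_{\alpha',\beta',2}$, where $y(w)=0$. For small $\kappa$, theorem~\ref{wcf} expresses the right side through the invariants of $w$ and its factors at that point. These are determined by lemma~\ref{aligned}.
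\end{pf}

\subsection*{The proof of theorem~\ref{main}}

If $v$ is not the class of a sheaf on $\XX$, then $J_\XX(v)=0$. More generally, this holds unless the leading coefficient of $P_v$ is positive. When it is positive, propositions~\ref{low} and~\ref{high} give
$$
J_\XX(v)=J^\sigma(v)\qquad\text{for some }\sigma\in\Stab^\dagger(\XX).
$$
The equivalence $\Psi$ is an isomorphism on moduli stacks of complexes, so the right side may be computed on $Y$. By theorem~\ref{stab}, $\sigma$ lies in $\Stab^\dagger(Y)$. Apply proposition~\ref{all} to $Y$ with the polarization $(L,\OO_Y)$. It expresses $J^\sigma(v)$ as a polynomial in the $J_Y(w)$. Exchanging the roles of $\XX$ and $Y$ gives the converse.

It remains to check universality. Every charge that we used is a formula in the numerical data and in auxiliary parameters. These parameters only had to be large enough, small enough, or generic, so for finitely many orbifolds with the same numerical data we can choose them in common. In each application of theorem~\ref{wcf}, we sum over the decompositions which occur for at least one of these orbifolds; for the others, the extra terms vanish. The quantities which decrease in our inductions are numerical, and their estimates hold with common constants. Hence the procedure terminates with one polynomial which is valid for all of them. \hfill$\blacksquare$

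\subsection*{The proof of corollary~\ref{cor}}

On a polarized Calabi-Yau threefold, every generalized DT invariant is a universal polynomial in the rank one invariants. This is the theorem of Feyzbakhsh and Thomas \cite{ft}, whose Bogomolov-Gieseker hypothesis is removed in \cite[theorem 6.1]{llpz}. The rank one invariants are determined by the Gromov-Witten invariants through the MNOP correspondence, proved by Pardon \cite{par}. The first part now follows from theorem~\ref{main}.

For the second part, the crepant resolutions of the two orbifolds are birational, so they are connected by a sequence of flops \cite{kol}. By theorem~\ref{stab}, the composite equivalence identifies the two components $\Stab^\dagger$. We conclude as in the proof of theorem~\ref{main}. \hfill$\blacksquare$

\end{document}
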